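\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{DEF}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\e{\varepsilon}
\def\Pp{\mathcal{P}^+}
\def\W{\mathcal{W}}
\def\dimH{\dim_{\mathcal H}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\numberwithin{equation}{section}

\begin{document}
\title[The oscillating Dirichlet boundary condition]{The Optimal Condition for Homogenization of the Oscillating Dirichlet Boundary Condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the bounded $C^1$ domains in which the Dirichlet problem for fully nonlinear elliptic equations, with periodically oscillating operator and boundary data, always homogenizes to a uniquely solvable limit problem. They are the domains whose boundary points with rational normal form a null set for every doubling measure. Zero surface measure is not enough, even for operators arbitrarily close to the Laplacian. For purely periodic operators in domains of finite type we obtain an algebraic rate of convergence.
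\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded $C^1$ domain with inner unit normal $\nu_x$. We study the limit as $\e\to0$ of the solutions of
\begin{equation}\label{eqn: eps}
\left\{\begin{array}{lll}
F(D^2u^\e,x,\tfrac x\e)=0&\hbox{in}&\Omega\\[1mm]
u^\e=g(x,\tfrac x\e)&\hbox{on}&\partial\Omega.
\end{array}\right.
\end{equation}
Here $F$ is uniformly elliptic with constants $0<\lambda<\Lambda$, $g$ is H\"older continuous, and both are $\Z^n$-periodic in the last variable. The full hypotheses are in Section \ref{subsec: operators}.

\medskip

If $g$ does not oscillate, the effective operator $\overline F$ was found by Evans \cite{Evans}, and a rate of convergence by Caffarelli and Souganidis \cite{CS}. Oscillating data in half spaces were treated by Barles and Mironescu \cite{BM}. Their cell problem, recalled in Section \ref{sec: cell}, gives an effective boundary value $\overline g(x)$ at every boundary point outside the set of \emph{rational boundary points}
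$$\Gamma=\Gamma(\Omega):=\{x\in\partial\Omega:\nu_x\in\R\Z^n\}.$$
The natural limit problem is therefore
\begin{equation}\label{eqn: hom}
\left\{\begin{array}{lll}
\overline F(D^2\overline u,x)=0&\hbox{in}&\Omega\\[1mm]
\lim_{x\to z}\overline u(x)=\overline g(z)&\hbox{for}&z\in\partial\Omega\setminus\Gamma.
\end{array}\right.
\end{equation}

Feldman \cite{F}, building on the work of Choi and Kim \cite{CK} on the Neumann problem, proved that \eqref{eqn: hom} has a unique bounded solution and that $u^\e$ converges to it, provided $\partial\Omega$ is $C^2$ and $\mathcal H^{\beta_0}(\Gamma)=0$. The exponent $\beta_0>0$ is that of a singular solution from \cite{ASS}, and it is at most $(n-1)\lambda/\Lambda$. Lee and Yoo \cite{LY} obtained a related result for countable $\Gamma$, and Zhang \cite{Zhang} studied the parabolic problem. Feldman and Kim \cite{FK} showed that for $n\ge3$ the function $\overline g$ can be discontinuous at every rational direction. To our knowledge the hypothesis of \cite{F} on $\Gamma$ has not been weakened, and no rate is known for general nonlinear $F$.

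More is known for linear systems in divergence form. G\'erard-Varet and Masmoudi \cite{GVM} proved an algebraic rate in uniformly convex domains, and Zhuge \cite{Zhuge} in domains of finite type. Kim, Lee and Shahgholian \cite{KLS} showed that in $C^{1,\alpha}$ domains the condition $\mathcal H^{n-1}(\Gamma)=0$ suffices. The same condition would suffice for \eqref{eqn: eps} if the boundary Alexandroff--Bakelman--Pucci estimate discussed in \cite{F} were true. We show that it does not suffice, and we find the condition that replaces it.

\medskip

A Borel set $E\subset\partial\Omega$ is \emph{thin} if it is null for every doubling measure on $\partial\Omega$. It is \emph{$(\lambda,\Lambda)$-negligible} if the maximum principle for bounded subsolutions of the Pucci maximal equation holds with no boundary condition on $E$ (Definition \ref{def: negligible}). Our first result describes the negligible sets.

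\begin{thm}[Comparison with partial boundary data]\label{thm: comparison}
Let $\Omega$ be a bounded Lipschitz domain and $E\subset\partial\Omega$ a Borel set.
\begin{enumerate}[(i)]
\item $E$ is $(\lambda,\Lambda)$-negligible for all $0<\lambda<\Lambda$ if and only if $E$ is thin.
\item If $\partial\Omega$ is $C^2$ and $\dimH E<n-1-C_n(1-\frac\lambda\Lambda)^2$, then $E$ is $(\lambda,\Lambda)$-negligible. The constant $C_n$ depends only on $n$.
\end{enumerate}
\end{thm}

By a \emph{perturbation} of $\Omega$ we mean a family $\Omega_\e=\Phi_\e(\Omega)$, where the $\Phi_\e$ are diffeomorphisms with $\|\Phi_\e-\mathrm{id}\|_{C^1(\R^n)}\to0$. Our main result is the following.

\begin{thm}[Homogenization]\label{thm: main}
For a bounded $C^1$ domain $\Omega$ the following are equivalent.
\begin{enumerate}[(i)]
\item $\Gamma(\Omega)$ is thin.
\item For all $F$ and $g$, problem \eqref{eqn: hom} has a unique bounded solution $\overline u$, and $u^\e\to\overline u$ locally uniformly in $\Omega$.
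\item For all $F$ and $g$ and every perturbation $\Omega_\e$, the solutions of \eqref{eqn: eps} in $\Omega_\e$ converge locally uniformly in $\Omega$.
\end{enumerate}
If $F$ ranges only over operators with given constants $(\lambda,\Lambda)$, the same equivalence holds with ``thin'' replaced by ``$(\lambda,\Lambda)$-negligible''.
\end{thm}

Convergence can also fail in a fixed smooth domain with $\mathcal H^{n-1}(\Gamma)=0$.

\begin{thm}[Failure of homogenization]\label{thm: failure}
Let $\Pp$ be the Pucci maximal operator with constants $0<\lambda<\Lambda$. There is a bounded $C^\infty$ domain with
$$\dimH\Gamma(\Omega)\le n-1-2^{-18}(1-\tfrac\lambda\Lambda)^2$$
in which the solutions of $\Pp(D^2u^\e)=0$, $u^\e|_{\partial\Omega}=\cos(2\pi x_n/\e)$, fail to converge at some interior point. Given $s>0$, one can have $\dimH\Gamma(\Omega)\le s$ if $\Lambda/\lambda$ is large enough.
\end{thm}

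A bounded $C^\infty$ domain is of \emph{finite type} if no hyperplane has contact of infinite order with its boundary. Every bounded domain with real analytic boundary is of finite type.

\begin{thm}[Rate of convergence]\label{thm: rate}
Let $\Omega$ be of finite type. Then $\Gamma(\Omega)$ is thin. If moreover $F=F(M,y)$ is positively homogeneous in $M$, there is $\gamma>0$ such that for every $\Omega'\Subset\Omega$,
$$\sup_{\Omega'}|u^\e-\overline u|\le C(\Omega',\Omega,F,g)\,\e^\gamma.$$
\end{thm}

\begin{rem}
Theorem \ref{thm: main} also covers every convex $C^1$ domain which has no $(n-1)$-dimensional face with rational normal, since the lower dimensional faces are porous (Lemma \ref{lem: porous}). A simple domain outside the scope of \cite{F} is a solid torus of revolution about the $x_3$-axis in $\R^3$, when $\Lambda\ge2\lambda$. There $\Gamma$ contains circles, while $\beta_0\le1$.
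\end{rem}

\begin{rem}
By Theorems \ref{thm: comparison}--\ref{thm: failure}, the codimension of $\Gamma$ in $\partial\Omega$ which guarantees homogenization in $C^2$ domains is comparable to $(1-\lambda/\Lambda)^2$, over the whole range of ellipticities. The hypothesis of \cite{F} requires codimension at least $(n-1)(1-\lambda/\Lambda)$. Indeed, $x_n|x|^{-1-(n-1)\lambda/\Lambda}$ solves the linear equation whose coefficient matrix has radial eigenvalue $\Lambda$ and tangential eigenvalues $\lambda$. Comparing it with the singular solution gives $\beta_0\le(n-1)\lambda/\Lambda$.
\end{rem}

\begin{rem}
We do not find the exact critical dimension or the best $\gamma$. Nor do we characterize the domains in which the unperturbed $u^\e$ merely converge. That property is sensitive to the position of the origin, as the case of rational half spaces in \cite{BM} shows.
\end{rem}

\begin{rem}
Several ideas come from potential theory. Martio \cite{Martio} showed that porous sets have zero harmonic measure for quasilinear divergence form equations, and Wu \cite{Wu93} studied the null sets of doubling measures. In the plane, doubling measures are realized as divergence form elliptic measures by means of quasiconformal maps \cite{CFK}. Singular elliptic measures in non-divergence form go back to Modica, Mortola and Salsa \cite{MMS}; see also \cite{Wu96}. We use lacunary series in the spirit of Wolff \cite{Wolff}, and the quadratic loss of dimension has a known analogue for quasisymmetric maps \cite{PS}.
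\end{rem}

\subsection{Outline of the Paper}
Section \ref{sec: setup} collects the assumptions, the results we quote, and examples of thin sets. Section \ref{sec: cell} treats the cell problem. Theorem \ref{thm: comparison} is proved in Section \ref{sec: partial}, where the key step is Lemma \ref{lem: doubling}. Theorems \ref{thm: main}--\ref{thm: rate} are proved in Section \ref{sec: general}.

\section{Set Up}\label{sec: setup}

\subsection{Notations}
We write $d(x)=\dist(x,\partial\Omega)$, $\Pi_\nu$ for the orthogonal projection onto $\nu^\perp$, and $|M|$ for the Euclidean norm of a matrix. Unless stated otherwise, $C$ and $c$ may depend on $n,\lambda,\Lambda,\Omega,F,g$, but not on the parameters $\e,\delta,r,R$ or on the boundary point considered. Equations hold in the viscosity sense \cite{CIL}.

\subsection{Rational and Irrational Directions}
Let $0<\delta\le\frac18$ and $R\ge1$. We call $\nu\in S^{n-1}$ \emph{$(\delta,R)$-good} if every translate of the cylinder
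$$Z=\{y:|\Pi_\nu y|\le R,\ |y\cdot\nu|\le\delta\}$$
meets $\Z^n$.

\begin{lem}\label{lem: good}
If $\nu$ is not $(\delta,R)$-good, there is $\xi\in\Z^n$ with $0<|\xi|\le C(n)/\delta$ and $|\Pi_\nu\xi|\le C(n)/R$. In particular, if $\nu\notin\R\Z^n$, then for each $\delta$ it is $(\delta,R)$-good for all large $R$.
\end{lem}
\begin{proof}
Khinchin's flatness theorem (see \cite{KL}) says that for any convex body disjoint from $\Z^n$ there is $\xi\in\Z^n\setminus\{0\}$ such that $y\mapsto\xi\cdot y$ has oscillation at most $C(n)$ on the body. On a translate of $Z$ this oscillation equals $2R|\Pi_\nu\xi|+2\delta|\xi\cdot\nu|$.
\end{proof}

\subsection{Assumptions on the Operators}\label{subsec: operators}
We work with the same class as \cite{F}:
$$F(M,x,y)=f(x,y)+F^x(M,y),\qquad F^x(M,y)=-\inf_b\sup_a\Tr(A^{ab}(x,y)M).$$
The symmetric matrices $A^{ab}$ satisfy $\lambda I\le A^{ab}\le\Lambda I$. The functions $A^{ab}$ and $f$ are bounded and Lipschitz, uniformly in $a,b$, and $g\in C^\alpha(\R^n\times\R^n)$ for some $\alpha\in(0,1)$. All are $\Z^n$-periodic in $y$. The number $\overline F(M,x)$ is the unique constant for which $F(M+D^2\chi,x,y)=\overline F(M,x)$ has a periodic solution $\chi(y)$.

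\begin{thm}[Interior homogenization]\label{thm: interior}
\
\begin{enumerate}[(i)]
\item \textup{(\cite{Evans})} $\overline F$ is uniformly elliptic with constants $(\lambda,\Lambda)$. Any locally uniform limit of solutions of $F(D^2u,x,x/\e_j)=0$, $\e_j\to0$, solves $\overline F(D^2u,x)=0$.
\item \textup{(\cite{CS})} Let $\Omega$ be smooth and let $F=F(M,y)$ be positively homogeneous. There are $C,\gamma_0>0$, depending only on $F$ and $\Omega$, such that the solutions of $F(D^2w^\e,x/\e)=0$ and $\overline F(D^2\overline w)=0$ with the same boundary data $\phi(x)$ satisfy $|w^\e-\overline w|\le C\|\phi\|_{C^3}\e^{\gamma_0}$ in $\Omega$.
\end{enumerate}
\end{thm}
The linear dependence on $\phi$ in (ii) follows from the case $\|\phi\|_{C^3}\le1$ by homogeneity.

\subsection{Maximal Operators and Comparison}
The Pucci maximal operator is
$$\Pp(M)=\max_{\lambda I\le A\le\Lambda I}\Tr(AM)=\Lambda\Tr M_+-\lambda\Tr M_-.$$
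It is subadditive, and $F=-\Pp$ belongs to our class. When no equation is named, \emph{subsolution} means an upper semicontinuous function with $\Pp(D^2w)\ge0$, and \emph{supersolution} refers to the opposite inequality.

\begin{thm}[{\cite[Section 2.4]{F}; see also \cite{IL}}]\label{thm: difference}
Let $G(M,x)$ be uniformly elliptic with constants $(\lambda,\Lambda)$, and suppose that $|G(M,x)-G(M,x')|\le C(1+|M|)|x-x'|$. If $G(D^2u,x)\le0\le G(D^2v,x)$ in an open set, then $\Pp(D^2(u-v))\ge0$ there.
\end{thm}

This applies to \eqref{eqn: eps} and to $F^x$. Let us check that it applies to $\overline F$. The correctors $\chi,\chi'$ for $(M,x)$ and $(M,x')$ have Lipschitz constant $C(1+|M|)$ by \cite{IL}. Put $\kappa=(1+|M|)/|x-x'|$. At a maximum of $\chi(y)-\chi'(y')-\frac\kappa2|y-y'|^2$ we have $|y-y'|\le C|x-x'|$. The theorem on sums \cite[Theorem 3.2 and Example 3.6]{CIL} then gives
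$$\overline F(M,x')-\overline F(M,x)\le C(1+|M|)|x-x'|+C\kappa|x-x'|^2\le C(1+|M|)|x-x'|.$$

\subsection{Regularity Results}
We use freely the Harnack inequality, the interior H\"older estimate, and the Evans--Krylov $C^{2,\alpha}$ estimate for $\Pp$; see \cite{CC}. We also use the following standard boundary estimate, which holds after decreasing $\alpha$. It follows by iterating the weak Harnack inequality, as in \cite[Section 9.9]{GT}.

\begin{lem}\label{lem: decay}
Let $U$ be a Lipschitz domain and $z\in\partial U$. Suppose that $\Pp(D^2w)\ge-a$ and $w\le m$ in $U\cap B_r(z)$, where $a,m\ge0$, and that $w\le0$ on $\partial U\cap B_r(z)$. Then
$$w(x)\le C(m+ar^2)(|x-z|/r)^\alpha\quad\hbox{in }U\cap B_r(z).$$
The constants depend only on $n,\lambda,\Lambda$ and the Lipschitz character of $U$.
\end{lem}

Consequently, decreasing $\alpha$ again, bounded solutions with $C^\alpha$ data are uniformly $C^\alpha$ up to the boundary. Letting $r\to\infty$ gives the maximum principle for bounded subsolutions in half spaces.

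\subsection{Doubling Measures and Thin Sets}
A Borel probability measure $\mu$ on $\partial\Omega$ is \emph{$D$-doubling} if $\mu(B_{2r}(z))\le D\mu(B_r(z))$ for all $z\in\partial\Omega$ and $r>0$. A weak limit of $D$-doubling measures is $D^2$-doubling.

Let $A$ be a smooth matrix field on $\R^n$ with $\lambda I\le A\le\Lambda I$. Its elliptic measure $\omega_A^x$ is defined by $u_A(x)=\int\phi\,d\omega^x_A$, where $\Tr(AD^2u_A)=0$ in $\Omega$ and $u_A=\phi$ on $\partial\Omega$.

\begin{thm}[\cite{Bauman,FGMS}]\label{thm: elliptic doubling}
If $\Omega$ is a bounded Lipschitz domain and $x\in\Omega$, then $\omega^x_A$ is doubling, with a constant depending only on $\Omega$, $x$ and $\Lambda/\lambda$.
\end{thm}

A set $E\subset\partial\Omega$ is \emph{$\kappa$-porous between the scales $r_1<r_0$} if for all $z\in E$ and $r\in[r_1,r_0]$ there is $z'\in\partial\Omega$ with $B_{\kappa r}(z')\subset B_r(z)\setminus E$. It is \emph{porous} if this holds for all $r_1>0$ with fixed $\kappa$ and $r_0$. The next fact is well known.

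\begin{lem}\label{lem: porous}
If $E$ is $\kappa$-porous between $r_1$ and $r_0$ and $\mu$ is $D$-doubling, then $\mu(E)\le C(r_1/r_0)^\theta$, where $C,\theta>0$ depend only on $\kappa$ and $D$. Hence countable unions of porous sets are thin.
\end{lem}
\begin{proof}
Let $E_r$ be the $r$-neighborhood of $E$, for $r\in[r_1,r_0]$, and let $\{z_i\}$ be a maximal $2r$-separated subset of $E$. The balls $B_{3r}(z_i)$ cover $E_r$. The balls $B_{\kappa r/2}(z_i')$ are disjoint and lie in $E_r\setminus E_{\kappa r/2}$. By doubling, $\mu(E_{\kappa r/2})\le(1-c)\mu(E_r)$. Now iterate.
\end{proof}

\begin{lem}\label{lem: finite type}
Let $\Omega$ be of finite type and let $\mu$ be $D$-doubling. There are $C,\theta>0$, depending only on $\Omega$ and $D$, such that
$$\mu\{x\in\partial\Omega:|\Pi_{\nu_x}e|\le\sigma\}\le C\sigma^\theta\quad\hbox{for all }e\in S^{n-1},\ \sigma>0.$$
In particular $\Gamma(\Omega)$ is thin.
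\end{lem}
\begin{proof}
The function $h_e(x)=|\Pi_{\nu_x}e|^2$ is the squared tangential gradient of $e\cdot x$, so it vanishes nowhere to infinite order. By compactness of $\partial\Omega\times S^{n-1}$, there is $m\ge1$ such that $\sum_{j\le m}|D^jh_e|\ge c$ in the charts of a finite atlas, uniformly in $e$.

Take a coordinate ball of radius $r\le r_0$, and let $P$ be the Taylor polynomial of $h_e$ of degree $m$ at its center. On this ball $a:=\sup|P|\ge cr^m$ and $|DP|\le Ca/r$. Hence $|P|\ge a/2$ on a smaller ball of radius $cr$. There $h_e\ge a/2-Cr^{m+1}\ge cr^m$, if $r_0$ is small. So $\{h_e\le\sigma^2\}$ is $c$-porous between $C\sigma^{2/m}$ and $cr_0$, and Lemma \ref{lem: porous} applies.
\end{proof}

\section{The Cell Problem}\label{sec: cell}

Fix $x_0\in\partial\Omega$ and write $\nu=\nu_{x_0}$. For $s\in\R$ let $v_s$ be the unique bounded solution of
\begin{equation*}
\left\{\begin{array}{lll}
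F^{x_0}(D^2v_s,y)=0&\hbox{in}&\{y\cdot\nu>s\}\\[1mm]
v_s=g(x_0,y)&\hbox{on}&\{y\cdot\nu=s\},
\end{array}\right.
\end{equation*}
and set $\overline g(x_0):=\limsup_{t\to\infty}v_0(t\nu)$. For $x_0\notin\Gamma$ this is a limit, and it is the homogenized boundary condition of \cite{BM,F}. The next lemma is \cite[Lemma 3.1]{F}, with goodness in place of the discrepancy.

\begin{lem}\label{lem: cell}
If $\nu$ is $(\delta,R)$-good and $T=R/\delta$, then $|v_s(y)-\overline g(x_0)|\le C\delta^\alpha$ whenever $y\cdot\nu\ge s+T$.
\end{lem}
\begin{proof}
By the H\"older estimate and comparison, $|v_s-v_{s'}|\le C|s-s'|^\alpha$ where both are defined. Suppose $y\cdot\nu-s=y'\cdot\nu-s'=T$, and choose $m\in\Z^n$ with $y'-y-m\in Z$. By periodicity, $v_{s'}(y')=v_{s'-m\cdot\nu}(y'-m)$. Since $|s'-m\cdot\nu-s|\le\delta$ and $|y'-m-y|\le2R$, the interior estimate in $B_T(y)$ gives
$$|v_{s'}(y')-v_s(y)|\le C\delta^\alpha+|v_s(y'-m)-v_s(y)|\le C\delta^\alpha.$$
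So all the values $v_s(y)$ with $y\cdot\nu=s+T$ lie in one closed interval of length $C\delta^\alpha$. By the maximum principle this interval contains the values with $y\cdot\nu\ge s+T$, and hence also $\overline g(x_0)$.
\end{proof}

\begin{ex}\label{ex: cos}
Let $F=-\Pp$ and $g(y)=\cos(2\pi\xi\cdot y)$ with $\xi\in\Z^n\setminus\{0\}$. If $\nu$ is irrational then $\Pi_\nu\xi\neq0$. An orthogonal change of variables and a dilation then turn $v_0$ into the solution $v$ in $\{y_n>0\}$ with data $\cos y_1$. By periodicity and the strong maximum principle, $\sup_{y_n=1}|v|<1$. Thus $\overline g$ is equal on $\partial\Omega\setminus\Gamma$ to a constant $m_0\in(-1,1)$, which does not depend on $\Omega$.
\end{ex}

\section{Comparison with Partial Boundary Data}\label{sec: partial}

In this section $\Omega$ is a bounded Lipschitz domain.

\begin{DEF}\label{def: negligible}
A Borel set $E\subset\partial\Omega$ is \emph{$(\lambda,\Lambda)$-negligible}, or just \emph{negligible}, if every subsolution $w$ in $\Omega$ which is bounded above and has $\limsup_{x\to z}w(x)\le0$ for all $z\in\partial\Omega\setminus E$ satisfies $w\le0$.
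\end{DEF}

For $\phi\in C(\partial\Omega)$ let $H\phi$ solve $\Pp(D^2H\phi)=0$ with boundary data $\phi$. For compact $K\subset\partial\Omega$ put
$$\phi_j=(1-j\dist(\cdot,K))_+,\qquad w_K=\lim_{j\to\infty}H\phi_j.$$
The limit is decreasing. It solves $\Pp(D^2w_K)=0$, takes values in $[0,1]$, and tends to $0$ at $\partial\Omega\setminus K$. By comparison with each $H\phi_j$,
\begin{equation}\label{eqn: maximal}
w\le w_K\quad\hbox{for every subsolution $w\le1$ with $\limsup w\le0$ on $\partial\Omega\setminus K$.}
\end{equation}
Let $\W_x$ be the weak closure of the set of all $\omega_A^x$. By Theorem \ref{thm: elliptic doubling}, its elements are doubling with a common constant.

\begin{lem}\label{lem: representation}
\
\begin{enumerate}[(i)]
\item $H\phi(x)=\max_{\omega\in\W_x}\int\phi\,d\omega$ and $w_K(x)=\max_{\omega\in\W_x}\omega(K)$.
\item $E$ is negligible if and only if $\omega(E)=0$ for all $x\in\Omega$ and $\omega\in\W_x$. In particular thin sets, and countable unions of negligible sets, are negligible.
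\item If $K$ is compact and not negligible, then $\sup_\Omega w_K=1$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Each $u_A$ is a subsolution, so $u_A\le H\phi$. Let $\eta>0$. By Lemma \ref{lem: decay} there is $\Omega'\Subset\Omega$ such that $H\phi\le u_A+\eta$ outside $\Omega'$, for every $A$. Since $D^2H\phi$ is continuous in $\Omega$, a partition of unity gives a smooth $A$, with $\lambda I\le A\le\Lambda I$, such that $\Tr(AD^2H\phi)\ge-\eta$ in $\Omega'$. For this $A$ we get $H\phi\le u_A+C\eta$. This proves the first formula.

It follows that $\omega(K)\le w_K(x)$ for $\omega\in\W_x$. Let $\omega_j$ be a maximizer for $\phi_j$, and let $\omega$ be a subsequential limit of the $\omega_j$. For $i\le j$ we have $\int\phi_i\,d\omega_j\ge H\phi_j(x)\ge w_K(x)$. Letting $j\to\infty$ and then $i\to\infty$ gives $\omega(K)\ge w_K(x)$.

(ii) If $E$ is negligible, then $w_K=0$ for every compact $K\subset E$, so $\omega(E)=0$ by inner regularity. Conversely, suppose that all $\omega(E)$ vanish, and let $w\le1$ be as in Definition \ref{def: negligible}. For $\eta>0$ the set $K=\{z\in\partial\Omega:\limsup_{x\to z}w(x)\ge\eta\}$ is a compact subset of $E$. By \eqref{eqn: maximal} and (i), $w-\eta\le w_K=0$.

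(iii) By (i) and (ii), $w_K\not\equiv0$. Apply \eqref{eqn: maximal} to $w=w_K/\sup w_K$.
\end{proof}

\subsection{Necessity of Thinness}
We show that every doubling measure is dominated by a Pucci operator. The idea is to integrate $D^2u$ along rays issuing from the boundary. A single ray contributes a coefficient matrix of rank one, but doubling makes the superposition uniformly elliptic.

\begin{lem}\label{lem: doubling}
Let $\mu$ be $D$-doubling and $x_*\in\Omega$. There is $N=N(\Omega,D)$ such that, if $\Lambda/\lambda\ge N$, then $\mu(K)\le Cw_K(x_*)$ for all compact $K\subset\partial\Omega$, with $C$ independent of $K$.
\end{lem}
\begin{proof}
1. Since $\Omega$ is Lipschitz, there are a continuous unit vector field $e$ on $\partial\Omega$ and $\kappa,t_0\in(0,1)$ with the following property. If $z\in\partial\Omega$, $0<t\le t_0$, and $\theta$ lies in $\Theta_z=\{\theta\in S^{n-1}:|\theta-e(z)|<\kappa\}$, then
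$$z+t\theta\in\Omega,\qquad z-t\theta\notin\Omega,\qquad d(z\pm t\theta)\ge\kappa t.$$
Let $V_z=\{z+t\theta:0<t<t_0,\ \theta\in\Theta_z\}$ and define
$$\mathcal A(x)=\int_{\partial\Omega}\mathbf 1_{V_z}(x)\,\frac{(x-z)\otimes(x-z)}{|x-z|^n}\,d\mu(z).$$
We claim that there are $d_0>0$ and $N$, depending only on $\Omega$ and $D$, such that the eigenvalues of $\mathcal A(x)$ are positive and have ratios at most $N$ whenever $d=d(x)<d_0$.

If $x\in V_z$ then $d\le|x-z|\le d/\kappa$. Therefore
\begin{equation}\label{eqn: A upper}
\mathcal A(x)\le d^{2-n}\mu(\overline B_{d/\kappa}(x))\,I.
\end{equation}
Let $\hat x\in\partial\Omega$ be nearest to $x$ and let $p$ be a unit vector. Choose $\theta\in S^{n-1}$ with $|\theta-e(\hat x)|\le\kappa/2$ and $|\theta\cdot p|\ge c(\kappa)$. The point $\hat x-2d\theta/\kappa$ is at distance at least $2d$ from $\Omega$, so $x-2d\theta/\kappa\notin\Omega$. Hence $z_0=x-t\theta\in\partial\Omega$ for some $t\in[d,2d/\kappa]$. If $c_1=c_1(\kappa)$ and $d_0$ are small, every $z\in\partial\Omega\cap B_{c_1d}(z_0)$ satisfies $x\in V_z$ and $|(x-z)\cdot p|\ge cd$. Thus
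$$\mathcal A(x)p\cdot p\ge c\,d^{2-n}\mu(B_{c_1d}(z_0)).$$
Since $\overline B_{d/\kappa}(x)\subset B_{4d/\kappa}(z_0)$, the claim follows from \eqref{eqn: A upper} and doubling.

2. Let $\Lambda/\lambda\ge N$, let $\phi\ge0$ be Lipschitz, and put $u=H\phi$. Where $d<d_0$, a positive multiple of $\mathcal A$ lies between $\lambda I$ and $\Lambda I$, so $\Tr(\mathcal AD^2u)\le0$. Since $u\in C^\alpha(\overline\Omega)$, the Evans--Krylov estimate gives $d|Du|+d^2|D^2u|\le C(\phi)d^\alpha$. Hence for $\theta\in\Theta_z$,
$$\phi(z)=u(z+t_0\theta)-t_0\,\theta\cdot Du(z+t_0\theta)+\int_0^{t_0}t\,D^2u(z+t\theta)\theta\cdot\theta\,dt,$$
and the integral converges absolutely, uniformly in $z$ and $\theta$. Integrate over $\theta\in\Theta_z$ and then against $d\mu(z)$. All the caps $\Theta_z$ have the same area, and $t\,dt\,d\theta=|x-z|^{2-n}dx$ for $x=z+t\theta$. By Fubini's theorem,
$$c\int\phi\,d\mu\le C\sup_{d\ge\kappa t_0}(u+|Du|)+\int_\Omega\Tr(\mathcal AD^2u)\,dx.$$
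We may discard the region $\{d<d_0\}$ from the last integral, and $\mathcal A$ is bounded on the rest. On compact subsets of $\Omega$ the Harnack and Evans--Krylov estimates give $u+|Du|+|D^2u|\le Cu(x_*)$. So $\int\phi\,d\mu\le CH\phi(x_*)$. Take $\phi=\phi_j$ and let $j\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: comparison}(i)]
Thin sets are negligible by Lemma \ref{lem: representation}. If $E$ is not thin, then $\mu(K)>0$ for some doubling $\mu$ and some compact $K\subset E$. For large $\Lambda/\lambda$, Lemma \ref{lem: doubling} gives $w_K\not\equiv0$, so $E$ is not negligible.
\end{proof}

\subsection{The Critical Dimension}
In this subsection we put $k=1-\lambda/\Lambda$ and normalize $\Lambda=1$, so that
$$\Pp(M)=\Tr M+k\Tr M_-.$$
Theorem \ref{thm: comparison}(ii) follows from an estimate at a single scale. Its proof uses one barrier for a whole union of balls.

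\begin{lem}\label{lem: one scale}
There are $k_0,p,C_0>0$, depending only on $n$, with the following property. Let $\partial\Omega$ be $C^2$, $k\le k_0$ and $\sigma=C_0k^2$. If $r$ is small and $K=\partial\Omega\cap\bigcup_{i=1}^N\overline B_r(z_i)$ with $z_i\in\partial\Omega$, then
$$w_K(x)\le C(x)\,(Nr^{n-1-\sigma})^p\quad\hbox{for }x\in\Omega.$$
\end{lem}
\begin{proof}
1. Fix a small $t_0$ such that $\Omega$ has exterior tangent balls of radius $2t_0$, and $d$ is $C^2$ with $t_0|D^2d|\le\frac1{4n}$ in $\Omega\cap\{d\le t_0\}$. Let $r<t_0/4$ and $t=d+r$. Put $z_i'=z_i-r\nu_{z_i}$ and $y_i=z_i'-t_0\nu_{z_i}$, and consider the sum of Poisson kernels
$$v(x)=r^{n-1}\sum_{i=1}^N\frac{|x-y_i|^2-t_0^2}{|x-z_i'|^n}.$$
For $x\in\overline\Omega$ we have $|x-y_i|\ge t_0+t(x)$. So $v$ is positive and harmonic in $B_{t(x)}(x)$, and
\begin{equation}\label{eqn: v bounds}
v\ge c\ \hbox{ on }K,\qquad v\le CNr^{n-1}\ \hbox{ on }\Omega\cap\{t\ge t_0/4\}.
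\end{equation}

2. In this step we work in the strip $S=\Omega\cap\{t<t_0\}$, and constants depend only on $n$. Let $\ell=\log v$, $a=t|D\ell|$ and $b=t^2|D^2\ell|$. Then $\Delta\ell=-|D\ell|^2$, and $t^j|D^j\ell|\le C$ for $1\le j\le3$. We have the identity $\Delta|D\ell|^2=2|D^2\ell|^2-4D^2\ell\,D\ell\cdot D\ell$. Hence the bounded function $q=a^2$ satisfies
$$t^2\Delta q\ge2b^2-4a^2b-8ab-Ca^2\ge b^2-C_1a^2,\qquad t|Dq|\le Ca,\qquad t^2|D^2q|\le C(a+b).$$
Put $\eta=1/(1+C_1)$ and $U=\ell-\eta q+\sigma\log t$. Since $t^2\Delta\log t\le-\frac12$,
$$t^2\Delta U\le-\eta(a^2+b^2)-\tfrac\sigma2,\qquad t|DU|\le C(a+\sigma),\qquad t^2|D^2U|\le C(a+b+\sigma).$$
It follows that
$$t^2\,\Pp(D^2U+p\,DU\otimes DU)\le-\eta(a^2+b^2)-\tfrac\sigma2+C_2k(a+b+\sigma)+C_2p(a^2+\sigma^2).$$
Choose $p$ with $C_2p\le\min(\frac\eta2,\frac18)$, and let $C_0=4C_2^2/\eta$. Choose $k_0\le\frac12$ so that $\sigma\le1$ and $C_2k\le\frac18$. The right side is then at most
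$$-\tfrac\eta2(a^2+b^2)+C_2k(a+b)-\tfrac\sigma4\le\tfrac{C_2^2k^2}\eta-\tfrac\sigma4=0.$$
So $e^{pU}$ is a supersolution in $S$. It is comparable to $(t^\sigma v)^p$.

3. The function $\sqrt t$ is also a supersolution in $S$, because $\Pp(D^2\sqrt t)\le t^{-3/2}(-\frac\lambda4+\frac18)\le0$. Let $m$ be the maximum of $w_K$ on $\Omega\cap\{t\ge t_0\}$. By \eqref{eqn: v bounds} and comparison,
$$w_K\le Cr^{-\sigma p}e^{pU}+m\sqrt{t/t_0}\quad\hbox{in }S.$$
By the maximum principle, $m\le\max_{t=t_0/4}w_K\le C(Nr^{n-1-\sigma})^p+\frac m2$. This bounds $m$, and the Harnack inequality gives the bound at every $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: comparison}(ii)]
Take $C_n=\max(C_0,n/k_0^2)$, so that only $k\le k_0$ needs to be considered. Let $\dimH E<s<n-1-\sigma$. For every $J$ we can cover $E$ by balls centered on $\partial\Omega$, with radii of the form $2^{-j}$, $j\ge J$, using at most $2^{js}$ balls of radius $2^{-j}$. By Lemmas \ref{lem: representation} and \ref{lem: one scale}, each $\omega\in\W_x$ satisfies
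$$\omega(E)\le C(x)\sum_{j\ge J}2^{-jp(n-1-\sigma-s)}.$$
Let $J\to\infty$ and apply Lemma \ref{lem: representation}(ii).
\end{proof}

We now show that the order $k^2$ is optimal.

\begin{lem}\label{lem: lacunary}
For each $k\in(0,1)$ there are a bounded $C^\infty$ domain $\Omega_0$, a relatively open set $\Sigma\subset\partial\Omega_0$ lying in $\{x_n=0\}$, and a compact $K\subset\Sigma$ which is not negligible and has $\dimH K\le n-1-2^{-18}k^2$.
\end{lem}
\begin{proof}
1. We first work in the variables $s=x_1$ and $t=x_n\in(0,1)$. Let
$$h(z)=\sum_{j\ge1}e^{i16^jz},\qquad v(s,t)=\operatorname{Re}h(s+it)=\sum_{j\ge1}e^{-16^jt}\cos(16^js).$$
Then $t|Dv|\le C$ and $\Pp(D^2v)=k|h''|$. Let $J=\bigcup_{j\in\Z}16^{-j}[1,2]$. For $t\in16^{-j}[1,2]$ the $j$th term of $h''$ dominates:
$$|h''|\ge16^{2j}\Big(e^{-2}-\sum_{l\ge1}16^{-2l}-\sum_{l\ge1}16^{2l}e^{-16^l}\Big)\ge\frac1{8t^2}.$$
The set $J$ has density $\frac14$ with respect to $dt/t$. Choose a continuous function $0\le\rho\le\mathbf 1_J$, with $\rho(16t)=\rho(t)$, whose mean with respect to $dt/t$ is $\frac3{16}$. Define
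$$b(t)=\frac1{16}\int_t^1\frac{\tau-t}{\tau^2}\Big(\frac18-\rho(\tau)\Big)d\tau,\qquad U=v+kb.$$
Then $16t^2b''=\frac18-\rho$, $t|b'|\le C$, and $b=-\frac1{256}\log\frac1t+O(1)$. For $t\in J$ we have $\Pp(D^2U)\ge k|h''|-k|b''|\ge k/(16t^2)$. For $t\notin J$ we have $\Pp(D^2U)\ge\Delta U=k/(128t^2)$. Since $t|DU|\le C$, the function $-e^{-pU}$ is a subsolution for small $p>0$.

On the lines $s\in\frac{2\pi}3+2\pi\Z$ every $\cos(16^js)$ equals $-\frac12$. So there is a constant $a$ such that $U<a$ on these lines and on $\{t\ge\frac12\}$. On the other hand $v(0,t)=\log_{16}\frac1t+O(1)$, so $U(0,t)\to\infty$ as $t\to0$. Let $G$ be a connected component of $\{U>a\}$. It is bounded and lies in $\{t<\frac12\}$. The function $W=(e^{-pa}-e^{-pU})\mathbf 1_G$ is a bounded continuous subsolution, positive on $G$.

2. Let $\beta=k/512$ and $K_0=\overline G\cap\{t=0\}$. We claim that $\dimH K_0\le1-\beta^2$. Put $a_j=e^{-16^jt}$. We use $e^x\le1+x+x^2$ for $|x|\le1$, and the fact that no nonempty signed sum of distinct powers of $16$ vanishes. This gives
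\begin{align*}
\frac1{2\pi}\int_0^{2\pi}e^{\beta v(s,t)}ds&\le\frac1{2\pi}\int_0^{2\pi}\prod_j\big(1+\beta^2a_j^2+\beta a_j\cos16^js\big)\,ds\\
&=\prod_j(1+\beta^2a_j^2)\le Ct^{-\beta^2}.
\end{align*}
Call $[i2^{-j},(i+1)2^{-j}]\times[2^{-j},2^{1-j}]$, $i\in\Z$, a square of generation $j$. If such a square meets $G$, then $v\ge2\beta\log2^j-C$ on all of it, since $t|Dv|\le C$. By Chebyshev's inequality on the line $t=2^{-j}$, at most $C2^{j(1-\beta^2)}$ squares of generation $j$ meet $G$.

Take $m$ so large that $G$ has a point above the height $2^{1-m}$. Consider the squares of generations $j\ge m$ that meet $G$. Group them into clusters, two squares being in the same cluster if a finite chain of touching squares of the family joins them. Each point of $G\cap\{t\le2^{1-m}\}$ is joined within this set to the height $2^{1-m}$. So every cluster contains a square of generation $m$. Hence there are finitely many clusters, and their closures cover $K_0$. For $1-\beta^2<\gamma<1$, the sum of the $\gamma$th powers of their diameters is at most
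$$\sum_Q(\diam Q)^\gamma\le C\sum_{j\ge m}2^{j(1-\beta^2-\gamma)}.$$
This tends to $0$ as $m\to\infty$, which proves the claim.

3. Write $x=(x',t)\in\R^n$ and $\psi=|x'|^2+\frac n\lambda t(2-t)$, so that $\Pp(D^2\psi)\le0$. For small $\eta>0$, $W(x_1,t)-\eta\psi$ is a subsolution in $\{0<t<1\}$ which is positive somewhere. It is negative for $|x'|\ge L$ if $L$ is large. Let $\Omega_0\subset\{0<t<1\}$ be a bounded smooth domain containing $\{|x'|<2L,\ 0<t<\frac34\}$. Put
$$\Sigma=\{|x'|<2L,\ t=0\},\qquad K=\{|x'|\le L,\ t=0,\ (x_1,0)\in K_0\}.$$
The upper limit of $W-\eta\psi$ is nonpositive on $\partial\Omega_0\setminus K$, so $K$ is not negligible. Finally $\dimH K\le n-2+\dimH K_0\le n-1-\beta^2$.
\end{proof}

\section{Homogenization in General Domains}\label{sec: general}

From now on $\Omega$ is a bounded $C^1$ domain. Let $u^\e$ solve \eqref{eqn: eps} in a perturbation $\Omega_\e$, possibly $\Omega_\e=\Omega$. These functions are uniformly bounded. The following lemma refines the blow-up argument of \cite{BM} and \cite[Lemma 5.2]{F}.

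\begin{lem}[Outside the boundary layer]\label{lem: layer}
Let $x_0\in\partial\Omega$, suppose that $\nu=\nu_{x_0}$ is $(\delta,R)$-good, and put $T=R/\delta$. There are $r,\e_0>0$ such that for $\e\le\e_0$,
\begin{equation}\label{eqn: layer}
|u^\e-\overline g(x_0)|\le C\delta^\alpha\quad\hbox{in }B_{\delta r}(x_0)\cap(\Omega_\e+T\e\nu).
\end{equation}
If $\Omega_\e=\Omega$ is $C^2$ and $F=F(M,y)$ is positively homogeneous, one can take $r=c\delta^3/R$ and $\e_0=\delta^2r/R$.
\end{lem}
\begin{proof}
1. We first show that for suitable $r$ and $\e_0$,
\begin{equation}\label{eqn: shifted}
|u^\e(z+T\e\nu)-\overline g(x_0)|\le C\delta^\alpha\quad\hbox{for }z\in\partial\Omega_\e\cap B_{2r}(x_0),\ \e\le\e_0.
\end{equation}
Let $\e_j\to0$ and $\partial\Omega_{\e_j}\ni z_j\to x_0$. Write $z_j/\e_j=m_j+\tau_j$ with $m_j\in\Z^n$ and, along a subsequence, $\tau_j\to\tau$. The functions $y\mapsto u^{\e_j}(\e_j(m_j+y))$ are uniformly $C^\alpha$ up to the boundary. Their domains converge locally in $C^1$ to $\{y\cdot\nu>\tau\cdot\nu\}$. Their operators converge to $F^{x_0}$, and their boundary data to $g(x_0,\cdot)$. By stability and uniqueness they converge to $v_{\tau\cdot\nu}$. Lemma \ref{lem: cell} gives $\lim_j|u^{\e_j}(z_j+T\e_j\nu)-\overline g(x_0)|\le C\delta^\alpha$. Since the sequences were arbitrary, \eqref{eqn: shifted} holds with $2C$ for all small $r$ and $\e_0$.

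2. Under the additional hypotheses put $L=T/\delta$, so that $r=c\delta/L$ and $L\e\le r$. In $B_{3r}(x_0)$ the boundary is a graph over $\nu^\perp$ with slope at most $Cr$. If $c$ is small and $z$ is as in \eqref{eqn: shifted}, it follows that $|(x-z)\cdot\nu|\le\delta\e$ on $\partial\Omega\cap B_{L\e}(z)$. Let $s=z\cdot\nu/\e-\delta$. Then $u^\e$ and $v_s(\cdot/\e)$ solve the same equation in $\Omega\cap B_{L\e}(z)$, and they differ by at most $C\delta^\alpha$ on $\partial\Omega\cap B_{L\e}(z)$. By Theorem \ref{thm: difference} and Lemma \ref{lem: decay}, they differ at $z+T\e\nu$ by at most $C\delta^\alpha+C(T/L)^\alpha\le C\delta^\alpha$. Now Lemma \ref{lem: cell} gives \eqref{eqn: shifted} with the stated $r$ and $\e_0$.

3. Let $U=\Omega_\e+T\e\nu$. In both cases we may assume that $T\e\le\delta r$, that $U\cap B_r(x_0)\subset\Omega_\e$, and that $\partial U$ has a point $z_1$ within $\delta r$ of $x_0$. By \eqref{eqn: shifted}, Lemma \ref{lem: decay} applies to $\pm(u^\e-\overline g(x_0))-C\delta^\alpha$ in $U\cap B_{r/2}(z_1)$. This gives \eqref{eqn: layer}.
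\end{proof}

\begin{lem}\label{lem: limits}
Every sequence $\e_j\to0$ has a subsequence along which $u^\e$ converges locally uniformly in $\Omega$ to a bounded solution of \eqref{eqn: hom}.
\end{lem}
\begin{proof}
The interior H\"older estimate gives a subsequential limit $u$, which solves the equation by Theorem \ref{thm: interior}(i). Let $x_0\notin\Gamma$. By Lemmas \ref{lem: good} and \ref{lem: layer}, for every $\delta$ we have $|u-\overline g(x_0)|\le C\delta^\alpha$ near $x_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
By Theorem \ref{thm: comparison}(i) it is enough to treat fixed $(\lambda,\Lambda)$.

1. Suppose $\Gamma$ is negligible. The difference of two bounded solutions of \eqref{eqn: hom} is a subsolution by Theorem \ref{thm: difference}, and it tends to $0$ on $\partial\Omega\setminus\Gamma$. So there is at most one bounded solution. Lemma \ref{lem: limits} now gives (ii) and (iii).

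2. Suppose $\Gamma$ is not negligible. By Lemma \ref{lem: representation}(ii), the compact set $K=\{x:\nu_x=\xi/|\xi|\}$ is not negligible for some $\xi\in\Z^n\setminus\{0\}$. For $F=-\Pp$ and $g=0$, both $0$ and $w_K$ solve \eqref{eqn: hom}. So (ii) fails.

To see that (iii) fails, take $F$, $g$ and $m_0$ as in Example \ref{ex: cos}, with this $\xi$. Fix $\theta>0$ with $1-11\theta>m_0$. By Lemma \ref{lem: representation} there are $x_*\in\Omega$ and $\omega\in\W_{x_*}$ with $\omega(K)\ge1-\theta$. We construct one perturbation with $u^\e(x_*)\to m_0$, and another with $u^\e(x_*)\ge1-11\theta$ for small $\e$. Interlacing them contradicts (iii).

3. Approximating a $C^1$ defining function by polynomials, we find real analytic domains which are images of $\Omega$ under diffeomorphisms tending to the identity in $C^1$. In each of them $u^\e\to m_0$, by Lemma \ref{lem: finite type} and Step 1. A diagonal choice gives the first perturbation.

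4. For the second, we turn the boundary near $K$ into a staircase whose steps lie in the planes where $g(x/\e)=1$. Let $\zeta:\R\to[0,1]$ be smooth and $1$-periodic, with $\zeta(s)=s$ on $[\theta,1-\theta]$. By averaging over $\tau\in[0,1]$ we find $\tau=\tau_\e$ such that
$$K_\e=\{x\in K:\xi\cdot x/\e-\tau\in[2\theta,1-2\theta]+\Z\}$$
has $\omega(K_\e)\ge(1-4\theta)\omega(K)\ge1-5\theta$. Let $0\le\chi_\e\le1$ be smooth, equal to $1$ within $\sqrt\e$ of $K$ and to $0$ beyond $3\sqrt\e$, with $|D\chi_\e|\le C/\sqrt\e$. For $x\in\partial\Omega$ define
$$\Phi_\e(x)=x-h_\e(x)\frac{\xi}{|\xi|^2},\qquad h_\e(x)=\e\chi_\e(x)\big(\tau+\zeta(\xi\cdot x/\e-\tau)\big).$$
Then $0\le h_\e\le2\e$. The tangential gradient of $h_\e$ is at most $C\sqrt\e+\|\zeta'\|_\infty\chi_\e|\Pi_{\nu_x}\xi|$. This tends to $0$ uniformly, because $\Pi_{\nu_x}\xi=0$ on $K$. Extending $h_\e$ from $\partial\Omega$ to $\R^n$ with comparable $C^1$ norm, we obtain a perturbation $\Omega_\e$. The boundary moves outward, so $\Omega\subset\Omega_\e$ for small $\e$.

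Fix a large $L$, and let $x\in K_\e$ and $x'\in\partial\Omega\cap B_{L\e}(x)$. For small $\e$, uniformly in these points, $\chi_\e(x')=1$ and $|\xi\cdot(x'-x)|\le\theta\e$. Hence $\xi\cdot\Phi_\e(x')/\e\in\Z$. So $u^\e=1$ on $\partial\Omega_\e\cap B_{L\e/2}(\Phi_\e(x))$. Lemma \ref{lem: decay} gives $u^\e\ge1-CL^{-\alpha}\ge1-\theta$ on $K_\e$. Since $u^\e\ge-1$ and $u^\e=H(u^\e|_{\partial\Omega})$ in $\Omega$, we conclude that
$$u^\e(x_*)\ge\int u^\e\,d\omega\ge1-11\theta.$$
This completes the proof.
\end{proof}

\subsection{Failure of Convergence in a Fixed Domain}

\begin{lem}\label{lem: fixed}
Let $\Omega_0$ be a bounded $C^\infty$ domain. Let $\Sigma\subset\partial\Omega_0$ be relatively open and contained in $\{x_n=1\}$, and let $K\subset\Sigma$ be compact and not negligible. Then there is a bounded $C^\infty$ domain $\Omega$ such that $\Gamma(\Omega)\setminus K$ is countable and, for $F=-\Pp$ and $g=\cos2\pi y_n$, the $u^\e$ fail to converge at some point of $\Omega$.
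\end{lem}
\begin{proof}
1. Let $w=w_K$ in $\Omega_0$ and $S=\{w>\frac12\}$, so that $\overline S\cap\partial\Omega_0\subset K$. By Lemma \ref{lem: representation}(iii) there are $x_*\in S$ and $m_1$ with $m_0<m_1<4w(x_*)-3$. Suppose that $\Omega=\Phi(\Omega_0)$, where the diffeomorphism $\Phi$ fixes every point of $\overline S\cup K$. If $1/\e\in\mathbb N$, then $u^\e=1$ on $K$ and $u^\e\ge-1$ everywhere. Comparison in $S$ gives $u^\e\ge4w-3$ there. It therefore suffices to choose $\Phi$ so that $\Gamma(\Omega)\setminus K$ is countable and $u^{\e_j}(x_*)\le m_1$ along some sequence $\e_j\to0$.

2. Take a locally finite cover of $\partial\Omega_0\setminus K$ by open balls $D_1,D_2,\dots$ whose closures miss $\overline S\cup K$. Let $j_0$ be such that $D_1,\dots,D_{j_0}$ cover $\partial\Omega_0\setminus\Sigma$. Let $\chi_j$ be smooth, positive in $D_j$ and zero elsewhere. We choose affine maps $\ell_j:\R^n\to\R^n$ inductively, with $\|\chi_j\ell_j\|_{C^j}\le2^{-j-1}$, and set
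$$\Phi_j=\mathrm{id}+\sum_{i\le j}\chi_i\ell_i,\qquad\Omega_j=\Phi_j(\Omega_0),\qquad\Phi=\lim_j\Phi_j.$$
All these maps are $C^\infty$ diffeomorphisms fixing $\overline S\cup K$.

Fix $\xi\in\Z^n\setminus\{0\}$. At each point of $\partial\Omega_0\cap D_j$, the tangential differential of $\xi\cdot\Phi_j$ is a surjective affine function of $\ell_j$. By the parametric form of Sard's theorem, for almost every $\ell_j$ the critical points of $\xi\cdot\Phi_j$ on $\partial\Omega_0\cap D_j$ are nondegenerate. We choose $\ell_j$ so that this holds for all $\xi$. Outside $D_j$ the maps $\Phi_j$ and $\Phi_{j-1}$ agree to infinite order. By induction, the critical points are nondegenerate in all of $O_j=\partial\Omega_0\cap\bigcup_{i\le j}D_i$. They correspond to the points of $\partial\Omega_j$ with normal parallel to $\xi$. So $\Gamma(\Omega_j)\cap\Phi_j(O_j)$ is countable. By local finiteness, $\Gamma(\Omega)\setminus K$ is countable too.

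3. Let $j\ge j_0$. The boundary of $\Omega_j$ consists of $\Phi_j(O_j)$, the flat relatively open set $\Sigma_j=\Sigma\setminus\bigcup_{i\le j}\overline{D_i}$, and a subset of finitely many spheres of dimension at most $n-2$. The last set is thin by Lemma \ref{lem: porous}.

Solve the problem in $\Omega_j$ with $1/\e\in\mathbb N+\frac12$, and let $u$ be a subsequential limit. By Lemma \ref{lem: limits}, $u$ has boundary value $m_0$ at all but countably many points of $\Phi_j(O_j)$. The data equal $-1$ on $\Sigma_j$, so by Lemma \ref{lem: decay} $u$ has boundary value $-1$ there. The remaining boundary points form a negligible set. Hence $u\le m_0$.

Thus there is $\e_j<1/j$ for which the solution in $\Omega_j$ is less than $m_1$ at $x_*$. With $\e_j$ fixed, this value depends continuously on the diffeomorphism in the $C^1$ norm, by the global H\"older estimate and comparison. We require all later $\ell_i$ to be so small that $u^{\e_j}(x_*)\le m_1$ also holds in $\Omega$. This places only finitely many smallness conditions on each $\ell_i$, so the induction can be carried out.
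\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: failure}]
Translate the sets of Lemma \ref{lem: lacunary} by $e_n$ and apply Lemma \ref{lem: fixed}. For the last assertion, fix any $\Omega_0$ and nonempty $\Sigma$ as in Lemma \ref{lem: fixed}. By a theorem of Wu \cite{Wu98}, every compact subset of $\R^n$ carries a doubling measure concentrated on a set of Hausdorff dimension at most $s$. Such a measure $\mu$ on $\partial\Omega_0$ has $\mu(\Sigma)>0$. So $\mu(K)>0$ for some compact $K\subset\Sigma$ with $\dimH K\le s$. By Lemma \ref{lem: doubling}, $K$ is not negligible for large $\Lambda/\lambda$, and Lemma \ref{lem: fixed} applies.
\end{proof}

\subsection{The Rate of Convergence}

\begin{proof}[Proof of Theorem \ref{thm: rate}]
By Lemma \ref{lem: finite type} the set $\Gamma$ is thin, so $u^\e\to\overline u$ and $\partial\Omega\setminus\Gamma$ is dense in $\partial\Omega$. Fix $x_*\in\Omega$, and let $\theta$ be the exponent of Lemma \ref{lem: finite type} for the measures in $\W_{x_*}$. For small $\delta$ put
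$$N=(n+1)/\theta,\qquad R=\delta^{-N},\qquad r=c\delta^3/R,\qquad\rho=\delta r/2,$$
with $c$ as in Lemma \ref{lem: layer}. Let $\e\le\delta^{2N+7}$. Then $\e\le\e_0$ and $T\e<\delta\rho$.

1. Let $\mathcal B$ be the set of $z\in\partial\Omega$ for which $\nu_z$ is not $(\delta,R)$-good, and let $K=\{z\in\partial\Omega:\dist(z,\mathcal B)\le1/R\}$. By Lemma \ref{lem: good} and the Lipschitz continuity of the normal, $K$ is covered by $C\delta^{-n}$ sets of the form $\{|\Pi_{\nu_z}e|\le C/R\}$. Lemmas \ref{lem: finite type} and \ref{lem: representation} and the Harnack inequality give
\begin{equation}\label{eqn: bad}
w_K\le C(\Omega')\delta^{-n}R^{-\theta}=C(\Omega')\delta\quad\hbox{in }\Omega'.
\end{equation}
For $z\in\mathcal B$, Lemma \ref{lem: decay} applied to $1-H\phi_j$ in $B_{1/R}(z)$ gives $w_K(z+\delta\rho\nu_z)\ge\frac12$.

2. Take a smooth partition of unity $\{\chi_i\}$ on $\partial\Omega$, with bounded overlap and $\|\chi_i\|_{C^3}\le C\rho^{-3}$, subordinate to balls $B_{\rho/2}(z_i)$ with $z_i\in\partial\Omega\setminus\Gamma$. Put $\phi=\sum_i\overline g(z_i)\chi_i$. Let $w^\e$ and $\overline w$ be as in Theorem \ref{thm: interior}(ii), so that
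\begin{equation}\label{eqn: interior rate}
|w^\e-\overline w|\le C\rho^{-3}\e^{\gamma_0}.
\end{equation}

Let $z\notin\mathcal B$. Sending $\e\to0$ in \eqref{eqn: layer} gives $|\overline u-\overline g(z)|\le C\delta^\alpha$ in $\Omega\cap B_{2\rho}(z)$. Hence $|\overline g(z_i)-\overline g(z)|\le C\delta^\alpha$ for $z_i\in B_{2\rho}(z)$, and so $|\phi-\overline g(z)|\le C\delta^\alpha$ on $\partial\Omega\cap B_\rho(z)$. By Lemma \ref{lem: decay}, $w^\e$ is within $C\delta^\alpha$ of $\overline g(z)$ at the point $z+\delta\rho\nu_z$. The same is true of $u^\e$, by \eqref{eqn: layer}.

3. Steps 1 and 2 show that
$$|u^\e-w^\e|\le C\delta^\alpha+Cw_K\quad\hbox{on }\Omega\cap\{d=\delta\rho\}.$$
By Theorem \ref{thm: difference} and comparison, this holds in $\Omega\cap\{d>\delta\rho\}$. By \eqref{eqn: bad} we get $|u^\e-w^\e|\le C(\Omega')\delta^\alpha$ in $\Omega'$, for all $\e\le\delta^{2N+7}$. Letting $\e\to0$ gives the same bound for $|\overline u-\overline w|$. Together with \eqref{eqn: interior rate},
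$$\sup_{\Omega'}|u^\e-\overline u|\le C(\Omega')\big(\delta^\alpha+\delta^{-3(N+4)}\e^{\gamma_0}\big).$$
Take $\delta=\e^a$ with $a=\min\big(\frac1{2N+7},\frac{\gamma_0}{3N+13}\big)$. The theorem follows with $\gamma=a\alpha$.
\end{proof}

\end{document}
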